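\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amsthm}
\usepackage[compress]{cite}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\title{Dbar dressing with large data and sharp amplitude growth for nonlinear Schr\"odinger equation with nonzero boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
The Dbar dressing method for the nonlinear Schr\"odinger (NLS) equation on a nonzero background is developed for compactly supported spectral data of any size. In the focusing case the Dbar problem is always solvable, and the potential grows at most linearly in $|x|+|t|$. For a breather gas, the largest possible growth rate along a ray is determined exactly by an equilibrium problem. As an application, the optimal order of amplitude growth in modulational instability is found: every Schwartz perturbation of the background has amplitude $O(t)$, and there are arbitrarily small Schwartz perturbations whose amplitude exceeds $ct$ along a sequence of times, for any $c<16/(3\pi)$. In the defocusing case a necessary and sufficient condition for global solvability is given.

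{\bf Keywords}: Dbar problem, nonlinear Schr\"odinger equation, nonzero boundary condition, breather gas, modulational instability
\end{abstract}

\section{Introduction}

The NLS equation with nonzero boundary condition (NZBC) is usually solved by inverse scattering \cite{FT,BK}. Zhu, Jiang and Wang \cite{ZJW} adapted the Dbar dressing method \cite{ZM} to it and recovered the $N$-soliton solutions. They assumed that a homogeneous integral equation has no nonzero solution. This is clear when the integral operator is small, but its kernel grows exponentially in $x$ and $t$.

Several special cases have since been treated. On zero background, Zhu and Liu \cite{ZL} proved well-posedness under a small norm condition, and Bertola, Grava and Orsatti \cite{BGO} proved solvability for a smooth density on a compact domain in the upper half-plane. On nonzero background, Falqui, Grava and Puntini \cite{FGP} constructed breather gases (see also \cite{WZMY}), and Bertola, Wang, Yan and Zhu \cite{BWYZ} analysed dark soliton gases on finitely many arcs.

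Less is known about the size of the solutions. Biondini and Mantzavinos \cite{BM} showed that generic, sufficiently localized perturbations of the focusing background without discrete spectrum develop into plane waves and a modulated elliptic wave of bounded amplitude. Kotani, Wang, Xu and Zhang \cite{KWXZ} proved global existence for all data with five bounded derivatives. Their bounds come from compactness and give no growth rate in time. To our knowledge, it was not known whether a localized perturbation of the background can become unbounded.

This paper settles the solvability hypothesis for both signs of the equation, for the data defined below, and determines how fast the solutions can grow. After scaling the background to $1$, the equation is
\begin{equation}\label{nls}
iq_t+q_{xx}-2\nu(|q|^2-1)q=0,\qquad \nu=\pm1 .
\end{equation}
Its Lax pair is $\psi_x=U\psi$, $\psi_t=V\psi$, where
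\begin{equation}\label{lax}
U=ik\sigma_3+Q,\quad V=-2kU+i\sigma_3(Q_x-Q^2+\nu),\quad
Q=\begin{pmatrix}0&q\\ \nu\bar q&0\end{pmatrix}.
\end{equation}
Let $Q_0$ be the value of $Q$ at $q=1$. For $z\in\C^0=\C\setminus\{0\}$ put
\[
k=\tfrac12\Big(z+\frac\nu z\Big),\quad \lambda=\tfrac12\Big(z-\frac\nu z\Big),\quad
\theta(z;x,t)=\lambda(x-2kt),\quad \gamma=1-\frac{\nu}{z^2}.
\]
For large $k$ we use the branch $z\sim2k$. We write $f^\#(z)=\overline{f(\bar z)}$, and $\psi_1,\psi_2$ for the columns of a matrix $\psi$.

The Dbar data are
\begin{equation}\label{data}
r=\begin{pmatrix}0&\beta\\ \alpha&0\end{pmatrix},\qquad
\beta(z)=\nu\alpha^\#(z)=\bar z^{-2}\alpha(\nu/z).
\end{equation}
These are the symmetries of \cite{ZJW}. We call $r$ \emph{admissible} if $\alpha,\beta$ are distributions with compact support in $\C^0$ and every point has a neighbourhood in which either
\begin{itemize}
\item[(L)] $\alpha,\beta\in L^p$ for some $p>2$, or
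\item[(T)] one of $\alpha,\beta$ vanishes.
\end{itemize}
This includes poles of any order, measures on curves, and densities that overlap each other, the continuous spectrum and the branch points. On rows $v=(v_1,v_2)$ define the involution $Sv(z)=\frac iz\,v(\nu/z)\sigma_3Q_0$.

\medskip\noindent
{\bf Problem P$(x,t)$.} {\sl Find a $2\times2$ matrix $\psi$ such that $\db\psi=\psi r$ in $\C^0$, $S\psi=\psi$, and}
\begin{equation}\label{norm}
\chi:=\psi e^{-i\theta\sigma_3}=I+a/z+O(z^{-2}),\qquad z\to\infty .
\end{equation}
The symmetry implies $\chi=\frac iz\sigma_3Q_0+O(1)$ at $z=0$, which is the second normalization in \cite{ZJW}. The potential is $q=-ia_{12}$.

\begin{theorem}\label{T1}
Let $\nu=-1$ and let $r$ be admissible. Then P$(x,t)$ has a unique solution for every $(x,t)\in\R^2$. The potential is a real-analytic solution of \eqref{nls}, and $|q(x,t)|\le C_r(1+|x|+|t|)$.
\end{theorem}

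The linear rate is sharp, and for breather gases the best constant can be found. Let $\nu=-1$ and $\iota(z)=-1/z$. Let $K$ be a compact subset of the upper half-plane $\C_+$ with $K\cap\iota K=\emptyset$. A complex measure $m$ on $K$ determines a unique admissible $r$ that vanishes near $\R$ and has $\alpha=\pi m$ in $\C_+$. Measures with $N$ atoms give the $N$-breather solutions. We write $\|m\|$ for the total variation. Put
\begin{equation}\label{g}
g(z,\zeta)=\log\left|\frac{(z-\bar\zeta)(1+z\zeta)}{(z-\zeta)(1+z\bar\zeta)}\right|,\qquad
\mathcal I(\mu)=\iint g\,d\mu\,d\mu .
\end{equation}
For $p=(x,t)$, let $\mu_p$ be the unique minimizer of $\frac12\mathcal I(\mu)-2\int\im\theta(z;p)\,d\mu$ among finite positive measures on $K$ (Lemma \ref{fek}). Set
\begin{equation}\label{Lam}
\Lambda_K(p)=2\int\im k(z)\,d\mu_p(z).
\end{equation}
Testing with small measures shows that $\Lambda_K(p)>0$ whenever $\im\theta(\cdot;p)>0$ on a subset of $K$ of positive capacity.

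\begin{theorem}\label{T2}
For every complex measure $m$ on $K$ and every $p\in\R^2$,
\begin{equation}\label{rate}
\limsup_{s\to+\infty}\frac{|q(sp)|}{s}\le\Lambda_K(p).
\end{equation}
Given countably many points $p$, there is an atomic $m$ of arbitrarily small total variation for which equality holds at all of them.
\end{theorem}

The next result concerns solutions that satisfy the boundary condition $q\to1$ at both ends. Let $\mathcal S$ be the Schwartz space on $\R$.

\begin{theorem}\label{T3}
Let $\nu=-1$.

(i) If $q$ solves \eqref{nls} and $q-1$ is a smooth $\mathcal S$-valued function on a time interval containing $0$, then $\|q(\cdot,t)\|_\infty\le C(1+|t|)$, where $C$ depends only on $q(\cdot,0)$.

(ii) For every $c<16/(3\pi)$ and every neighbourhood $\mathcal U$ of $0$ in $\mathcal S$, there is a solution with $q-1\in C^\infty(\R;\mathcal S)$, $q(\cdot,0)-1\in\mathcal U$, and
\[
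\limsup_{t\to+\infty}\frac{|q(0,t)|}{t}>c .
\]
\end{theorem}

In the defocusing case solvability can fail. Let $J$ be the smallest closed interval containing $[-1,1]$ and $k(\R\cap\supp r)$.

\begin{theorem}\label{T4}
Let $\nu=1$ and let $r$ be admissible. The following are equivalent.
\begin{itemize}
\item[(a)] P$(x,t)$ is solvable for all $(x,t)\in\R^2$.
\item[(b)] For some $t_0$, P$(x,t_0)$ is solvable for all $x\in\R$.
\item[(c)] At some point P is solvable and $\phi(k)=\chi_{21}/\chi_{11}$ continues from $k=\infty$ to a holomorphic function on $\C\setminus J$ with $|\phi|\le1$.
\end{itemize}
In this case $q$ is a real-analytic solution of \eqref{nls} and $|q|\le|J|/2$. If $\supp\alpha\subset\C_+$, these conditions are also equivalent to the following.
\begin{itemize}
\item[(d)] There is a finite measure $\mu\ge0$, with compact support in the open upper unit semicircle, such that $\langle\alpha,z^n\rangle=\pi\int\zeta^{n+1}d\mu(\zeta)$ for all $n\ge0$.
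\end{itemize}
\end{theorem}

The proofs use several known ideas. Existence in Theorem \ref{T1} rests on a Dbar version of Zhou's vanishing lemma \cite{Zhou}. That assertion and (c)$\Rightarrow$(a) are counterparts of the non-vanishing of tau functions in \cite{KWXZ}. The link between such wave functions and Weyl functions goes back, for KdV, to Johnson \cite{Joh}, and bounds like $|q|\le|J|/2$ are known for reflectionless Dirac operators \cite{RZ}. Our factorization is a Darboux transformation in loop group form \cite{TU}. It is known that the amplitudes of finitely many solitons or breathers can be made to add \cite{Slu,GGJ}. Energies of the type \eqref{g} occur in Lax--Levermore theory \cite{LL} and in the theory of gases \cite{ET,KT}. The new step is to place the Darboux poles at weighted Fekete points. The same points give the upper bound and allow a collision of $O(s)$ breathers at $sp$ to be produced by a rapidly decreasing change of the data.

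Section 2 treats the Dbar problem at one point $(x,t)$. Section 3 gives the dressing and the linear upper bounds. Theorems \ref{T2} and \ref{T3}(ii) are proved in Section 4, and Theorem \ref{T4} in Section 5. Conclusions follow in Section 6. Two lemmas from potential theory are proved in the Appendix.

\section{Dbar-problem with large data}

For a row $v$ the equation reads $\db v_1=v_2\alpha$, $\db v_2=v_1\beta$. In case (L) we require $v$ to be continuous. In case (T), say with $\beta=0$, the entry $v_2$ is holomorphic and $v_1$ is a distribution, so the products are defined. Let $\mathcal Cf=\frac1{\pi z}*f$, so that $\db\,\mathcal Cf=f$.

On a small disc $D$ the solutions are exactly
\begin{equation}\label{loc}
v=eG,\qquad e\ \text{a holomorphic row},
\end{equation}
for a fixed matrix $G$ with holomorphic nonvanishing determinant. In case (T) with $\beta=0$, take $G=\left(\begin{smallmatrix}1&0\\ \mathcal C\alpha&1\end{smallmatrix}\right)$. In case (L), solve $G=I+\mathcal C(Gr1_D)$ by iteration. For small $D$ this gives $G\in W^{1,p}$ uniformly close to $I$, and $\db(vG^{-1})=0$. It follows that the Wronskian $W(v,w)=v_1w_2-v_2w_1$ of two solutions is holomorphic.

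By \eqref{data}, the maps $S$ and $v\mapsto v^\dagger=(v_2^\#,\nu v_1^\#)$ take solutions to solutions. They commute, and
\begin{equation}\label{WS}
W(Sv,Sw)(z)=-\nu z^{-2}\,W(v,w)(\nu/z).
\end{equation}
The matrix $\chi(z;x,t)$ solves P$(0,0)$ for the admissible data $\alpha e^{-2i\theta}$, $\beta e^{2i\theta}$. So any point $(x,t)$ can be moved to the origin.

\begin{lemma}\label{uniq}
Let $\psi$ solve P$(x,t)$. Then $\det\psi=\gamma$. Every $S$-invariant solution $v$, on an open set invariant under $z\mapsto\nu/z$, has the form $v=e(k)\psi$ with $e$ holomorphic. The solution $\psi$ is unique, and
\begin{equation}\label{conj}
\psi_{11}=\psi_{22}^\#,\qquad \psi_{12}=\nu\psi_{21}^\# .
\end{equation}
\end{lemma}

\begin{proof}
If $v,w$ are $S$-invariant, then $W(v,w)/\gamma$ is invariant under $z\mapsto\nu/z$ by \eqref{WS}. Its poles at the fixed points $z^2=\nu$ are at most simple, but invariance forces them to have even order. Hence it is a holomorphic function of $k$. In particular $\det\psi/\gamma$ is entire in $k$ and tends to $1$, so it equals $1$. Cramer's rule now gives $v=e(k)\psi$. A second solution is $E(k)\psi$ with $E$ entire and $E\to I$, so $E=I$. Applying uniqueness to the rows transformed by $\dagger$ gives \eqref{conj}.
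\end{proof}

\begin{lemma}\label{van}
Let $\nu=-1$ and let $r$ be admissible. A solution of $\db y=yr$ on $\C$ that tends to $0$ at $\infty$ is zero. Problem P$(x,t)$ is solvable for all $(x,t)$.
\end{lemma}

\begin{proof}
The function $W(y,y^\dagger)$ is entire and tends to $0$, so it vanishes. For large real $z$ it equals $-|y_1|^2-|y_2|^2$. Thus $y=0$ near $\infty$, and by \eqref{loc} and connectedness $y=0$ everywhere.

By \eqref{loc}, the solutions, taken holomorphic at $0$ and $\infty$, are the sections of a holomorphic rank two bundle on the sphere. The Wronskian trivializes its determinant. By the Birkhoff--Grothendieck theorem the bundle is $\mathcal O(n)\oplus\mathcal O(-n)$ with $n\ge0$. If $n\ge1$, it has a nonzero section vanishing at $\infty$, which we have excluded. So the bundle is trivial, and there is a matrix solution $Y$ on $\C$ with $Y(\infty)=I$ and $\det Y=1$. Put
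\[
\chi=\Big(I+\frac iz\sigma_3Q_0Y(0)^{-1}\Big)Y .
\]
Both $\chi$ and $S\chi$ tend to $I$ at $\infty$ and have principal part $\frac iz\sigma_3Q_0$ at $0$. By the first assertion $S\chi=\chi$. This solves P$(0,0)$, which suffices.
\end{proof}

This proves the hypothesis of \cite{ZJW} for $\nu=-1$. For $\nu=1$ the symmetry must be part of the problem, because the unrestricted hypothesis fails even for one dark soliton. Indeed, let $\alpha e^{-2i\theta}=\pi w\zeta\delta_\zeta$ with $|\zeta|=1$, $\im\zeta>0$ and $w>0$. The homogeneous system has determinant $1-w^2/(2\im\zeta)^2$, which vanishes on a line in the $(x,t)$ plane.

\section{Dbar dressing and linear bounds}

\begin{lemma}\label{dress}
For either sign, the set where P is solvable is open. On it $q$ is real-analytic, $\psi$ satisfies the Lax pair \eqref{lax}, and $q$ solves \eqref{nls}.
\end{lemma}

\begin{proof}
Let $\psi^0=\chi^0e^{i\theta(p_0)\sigma_3}$ solve P$(p_0)$. For $p$ near $p_0$, the matrix
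\[
G=\chi^0e^{-i\theta(p-p_0)\sigma_3}(\chi^0)^{-1}
\]
is close to $I$ in the Wiener algebra of a large circle $|k|=R$. Let $P_+$ project onto nonnegative powers of $k$. A Neumann series solves $T+P_+(T(G-I))=I$, analytically in $p$. Then $T$ is holomorphic inside the circle, $N=TG$ is holomorphic outside, and $N(\infty)=I$. The formula $T=NG^{-1}$ continues $T$ to an entire function. So $\psi=T\psi^0$ solves P$(p)$, with $\chi=N\chi^0$, and $\det T=1$.

The functions $\psi_x\psi^{-1}=T_xT^{-1}$ and $\psi_t\psi^{-1}=T_tT^{-1}$ are entire in $k$. By \eqref{norm} and Liouville's theorem,
\[
\psi_x\psi^{-1}=ik\sigma_3+\tfrac i2[a,\sigma_3],\qquad
\psi_t\psi^{-1}=-2k\,\psi_x\psi^{-1}+a_x .
\]
By \eqref{conj} the off-diagonal part of $a$ is $i\sigma_3Q$, so the first matrix is $U$. The $z^{-1}$ terms of $\chi_x=U\chi-i\lambda\chi\sigma_3$ show that the diagonal part of $a_x$ is $i\sigma_3(\nu-Q^2)$. So the second matrix is $V$. The compatibility condition is \eqref{nls}.
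\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Only the bound remains. Fix $R>1$ such that $|k|<R$ on $\supp r$, and put $M=\chi/\sqrt\gamma$ for $|k|\ge R$. By Lemma \ref{uniq}, $\det M=1$ and $M$ is unitary for real $k$. In particular $\tr a=0$. The entire function $T=\psi(x,t)\psi(0,0)^{-1}$ is unitary on $\R$, because $U$ and $V$ are skew-Hermitian there. Moreover
\[
M(k;x,t)=T(k)M(k;0,0)e^{-i\theta\sigma_3}.
\]
Hence Lemma \ref{alt} applies with $D=C_r(1+|x|+|t|)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}(i)]
We use the following standard properties of Jost solutions, which come from their Volterra equations; see \cite{BK}. Let $\Phi=(\Phi_1,\Phi_2)$ solve both Lax equations, with $\Phi_1$ as $x\to+\infty$ and $\Phi_2$ as $x\to-\infty$ asymptotic to the corresponding columns of $(I+\frac iz\sigma_3Q_0)e^{i\theta\sigma_3}$. Then $M=\gamma^{-1/2}\Phi e^{-i\theta\sigma_3}$ is continuous on $\{\im k\ge0,\ |k|\ge2\}$ and holomorphic inside. As $k\to\infty$ there,
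\[
M=I+\frac{a}{2k}+O(k^{-2}),\qquad a_{12}=iq,\quad a_{21}=i\bar q .
\]
For fixed $t$, the matrix $a$ is bounded and the error is uniform in $x$.

Choose $R\ge2$ so that $\|M(k;x,0)^{\pm1}\|\le2$ for all $x$ and $|k|\ge R$. For real $k$ the columns of $M$ have length one, since $U$ is skew-Hermitian. By the expansion their inner product is $O(k^{-2})$. So $\log\|M(k;x,0)\|\le Ck^{-2}$ for real $|k|\ge R$.

Fix $x$, and let $T(k)$ be the transfer matrix of $\psi_t=V\psi$ from $0$ to $t$. It is entire, unitary on $\R$, and has determinant $1$. We have
\[
M(k;x,t)=T(k)M(k;x,0)e^{2ik\lambda t\sigma_3}.
\]
So $\|M\|$ is independent of $t$ for real $k$. Also $\det M$, and hence $\tr a$, is independent of $t$. Lemma \ref{alt} applies with $D=C(1+|t|)$, uniformly in $x$.
\end{proof}

\section{Growing solutions of focusing NLS with NZBC}

In this section $\nu=-1$. Fix a compact neighbourhood $K'\subset\C_+$ of $K$ with $K'\cap\iota K'=\emptyset$. Let $\chi[m]$ and $q[m]$ be the solution and the potential at $(0,0)$ for a measure $m$ on $K$. Thus
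\[
q(p)=q[e^{-2i\theta(\cdot;p)}m],\qquad \chi[0]=\begin{pmatrix}1&i/z\\ i/z&1\end{pmatrix}.
\]

\subsection{Estimates and factorization}

\begin{lemma}\label{bdd}
If $\|m\|\le A$, then, with $C=C(A,K,K')$,
\begin{equation}\label{b1}
|q[m]|+\sup_{K'}|\chi_2[m]|\le C,\qquad
|\chi[m](z)-\chi[0](z)|\le\frac{C\|m\|}{\dist(z,\supp r)} .
\end{equation}
For any two measures on $K$, with $\chi=\chi[m]$ and $\tilde\chi=\chi[\tilde m]$,
\begin{equation}\label{diff}
i\big(q[\tilde m]-q[m]\big)=\int\chi_{12}\tilde\chi_{12}\,d(m-\tilde m)
+\overline{\int\chi_{22}\tilde\chi_{22}\,d(m-\tilde m)} .
\end{equation}
In particular $q[m]$ is Lipschitz in $m$ on bounded sets.
\end{lemma}

\begin{proof}
Let a bar over a set denote complex conjugation. The measures $\alpha$ and $\beta$ are carried by the disjoint compact sets $Z=K\cup\iota\bar K$ and $\bar Z$, and
\begin{equation}\label{ie}
\chi=\chi[0]+\big(\mathcal C(\chi_2\alpha),\ \mathcal C(\chi_1\beta)\big).
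\end{equation}
So \eqref{b1} follows from a bound for $N=\max_Z|\chi_2|+\max_{\bar Z}|\chi_1|$. Suppose $N_n\to\infty$ for measures with $\|m_n\|\le A$. Pass to a subsequence along which $r_n$ and $\chi[m_n]r_n/N_n$ converge weak$^*$. By \eqref{ie}, the columns of $\chi[m_n]/N_n$ converge uniformly on $\bar Z$ and $Z$ respectively. The limit $y$ is nonzero and satisfies $y=\mathcal C(yr)$ for the limiting data. This contradicts Lemma \ref{van}.

Let $W$ be the Wronskian of the first rows of $\chi$ and $\tilde\chi$. At infinity $W=i(q[\tilde m]-q[m])/z+O(z^{-2})$. By \eqref{WS} the form $W\,dz$ is invariant under $\iota$. So in Cauchy's theorem $0$ contributes as much as $\infty$, and $\iota K\cup\iota\bar K$ as much as $K\cup\bar K$. Therefore the left side of \eqref{diff} is $\frac1{2\pi i}\oint W\,dz$ around $K$ and $\bar K$. By \eqref{ie} and $\chi_{11}=\chi_{22}^\#$, these two integrals are the terms on the right.
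\end{proof}

For a finite set $X\subset K$ define
\begin{equation}\label{B}
b(z)=\prod_{\zeta\in X}\frac{z-\zeta}{z-\bar\zeta},\qquad
B(z)=\frac{b(z)}{b(-1/z)},\qquad h(X)=2\sum_{\zeta\in X}\im k(\zeta).
\end{equation}
Note that $-\log|B(z)|=\sum_{\zeta\in X}g(z,\zeta)$.

\begin{lemma}\label{fac}
(i) For every measure $m$ on $K$,
\begin{equation}\label{up}
|q[m]|\le|q[Bm]|+h(X),\qquad |b(-1/z)\,\chi_2[m]|\le|\chi_2[Bm]|\ \text{ on }K' .
\end{equation}
(ii) Let $m_0$ be a measure on $K$, let $X'\subset X\setminus\supp m_0$, and put $(w_1,w_2)=(1,1)\chi[Bm_0]$. Suppose $w_2\ne0$ on $X'$, and set
\begin{equation}\label{c}
m=m_0+\sum_{\zeta\in X'}c_\zeta\delta_\zeta,\qquad c_\zeta=\frac{w_1(\zeta)}{w_2(\zeta)B'(\zeta)} .
\end{equation}
Then $|q[m]|\ge h(X)-2h(X\setminus X')-|q[Bm_0]|$.
\end{lemma}

\begin{proof}
Call a matrix $\Theta(k)$ inner if it is holomorphic on the closed upper half-plane and at $\infty$, and unitary on $\R$. Then $\|\Theta\|\le1$ in $\C_+$, so
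\[
\Theta=\Theta(\infty)\big(I-iH/k+O(k^{-2})\big),\qquad H\ge0 .
\]
Since $\det\Theta$ is a Blaschke product, $\tr H$ is twice the sum of the imaginary parts of its zeros. Also $2|H_{12}|\le\tr H$.

(i) Let $D={\rm diag}(b(z),b(-1/z))$. The rows of $\chi[m]D$ are $S$-invariant. Near the closed upper half-plane they solve the Dbar equation with data $Bm$. By Lemma \ref{uniq},
\begin{equation}\label{Th}
\chi[m]D=\Theta(k)\chi[Bm]
\end{equation}
with $\Theta$ holomorphic for $\im k\ge0$. The matrices $\chi/\sqrt\gamma$ and $D$ are unitary on $\R$ and holomorphic at $\infty$, so $\Theta$ is inner. Its determinant $b(z)b(-1/z)$ has simple zeros at the distinct points $k(\zeta)$, $\zeta\in X$. Hence $\tr H=h(X)$. The $z^{-1}$ terms in the $(1,2)$ entry of \eqref{Th} give
\begin{equation}\label{qH}
b(0)\,q[m]=q[Bm]-2H_{12},\qquad |b(0)|=1 .
\end{equation}
This and the second column of \eqref{Th} prove \eqref{up}.

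(ii) Here $Bm=Bm_0$. At $\zeta\in X'$ the column $\chi_1[m]$ has a simple pole with residue $c_\zeta\chi_2[m](\zeta)$. So $(\chi[m]D)(\zeta)$ annihilates $u=(1,-c_\zeta B'(\zeta))^T$. By \eqref{c}, the nonzero vector $\chi[Bm](\zeta)u$ is parallel to $(1,-1)^T$. Let $\Pi$ be the orthogonal projection onto this line. Then \eqref{Th} gives $\Theta(k(\zeta))\Pi=0$ for all $\zeta\in X'$. Therefore
\[
\Theta^0=\Theta\,(I-\Pi)+\Theta\,\Pi\prod_{\zeta\in X'}\frac{k-\overline{k(\zeta)}}{k-k(\zeta)}
\]
is inner. Its coefficient $H^0$ satisfies $H=H^0+h(X')\Pi$ and $\tr H^0=h(X\setminus X')$. Since $\Pi_{12}=-1/2$, we get $2|H_{12}|\ge h(X')-h(X\setminus X')$. Now use \eqref{qH}.
\end{proof}

\subsection{Exact growth rate of breather gases}

Fix $p$ and write $\theta_s=\theta(\cdot;sp)$. Apply Lemma \ref{fek} to the fields $\varphi_s=2\im\theta_s$. It gives sets $X_s$ with
\[
\|B_se^{-2i\theta_s}m\|\le\|m\|,\qquad h(X_s)/s\to\Lambda_K(p).
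\]
By \eqref{up} and \eqref{b1}, $|q(sp)|\le C+h(X_s)$. This proves the inequality \eqref{rate}. Since $X_s$ has $O(s)$ points, $|b(-1/z)|\ge e^{-Cs}$ on $K'$. So \eqref{up} also gives, for large $s$,
\begin{equation}\label{exp}
\sup_{K'}|\chi_2[e^{-2i\theta_s}m]|\le e^{Cs}\qquad\text{uniformly in }\|m\|\le1 .
\end{equation}

The next lemma adds one large peak to a given solution.

\begin{lemma}\label{peak}
Let $m_0$ be a measure on $K$ with support $F$, and let $\varepsilon>0$. For all large $s$ there is a measure $\kappa_s$ on $K$ with $O(s)$ atoms, each of size $O(e^{-s^{3/4}})$, such that the potential of $m_0+\kappa_s$ satisfies
\[
|q(sp)|\ge s\Big(\Lambda_K(p)-4\int_F\im k\,d\mu_p-\varepsilon\Big).
\]
\end{lemma}

\begin{proof}
Let $F_d=\{z\in K:\dist(z,F)\le d\}$, with $d>0$ so small that $4\int_{F_d\setminus F}\im k\,d\mu_p<\varepsilon/2$. Take a real continuous function $\ell$ equal to $1$ on $F$ and to $-1$ on $K\setminus F_d$. Apply Lemma \ref{fek} to $\varphi_s=2\im\theta_s+s^{3/4}\ell$, and put $X'=X_s\setminus F_d$. Then
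\[
|B_se^{-2i\theta_s}|\le e^{-s^{3/4}}\ \text{ on }F,\qquad
|e^{2i\theta_s}/B_s'|\le Ce^{-s^{3/4}}\ \text{ on }X' .
\]
Use Lemma \ref{fac}(ii) with $e^{-2i\theta_s}m_0$ in place of $m_0$. By the first estimate and \eqref{b1}, $(w_1,w_2)\to(1+i/z)(1,1)$ uniformly on $K\setminus F_d$. So $w_1/w_2\to1$ there. By the second estimate,
\[
\kappa_s=\sum_{\zeta\in X'}c_\zeta e^{2i\theta_s(\zeta)}\delta_\zeta
\]
has atoms of the required size. Lemma \ref{fac}(ii) gives $|q(sp)|\ge h(X_s)-2h(X_s\cap F_d)-C$. Finally $h(X_s)/s\to\Lambda_K(p)$, and since $F_d$ is closed, $\limsup h(X_s\cap F_d)/s\le2\int_{F_d}\im k\,d\mu_p$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{T2}]
List the given points as $p_1,p_2,\dots$, each occurring infinitely often. Fix $\varepsilon>0$ and start from $m_0=0$. Suppose $m_{n-1}$ has finite support. This support is $\mu_{p_n}$-null, because a measure of finite energy has no atoms. By Lemma \ref{peak} we can choose $s_n\ge n$ and $m_n=m_{n-1}+\kappa_{s_n}$ such that $\|\kappa_{s_n}\|\le\varepsilon2^{-n}$ and the potential of $m_n$ satisfies
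\[
|q(s_np_n)|\ge s_n\big(\Lambda_K(p_n)-1/n\big).
\]
By Lemma \ref{bdd} we can take $s_n$ so large that each earlier value $q(s_jp_j)$ changes by at most $2^{-n}$. The limit $m$ is atomic and $\|m\|\le\varepsilon$. Its potential satisfies $|q(s_np_n)|\ge s_n(\Lambda_K(p_n)-1/n)-1$ for all $n$.
\end{proof}

Convolving $m$ with a narrow radial mollifier does not change its integrals against functions holomorphic in a slightly larger set. By \eqref{diff} it does not change $q$. Take for $K$ a disc in $\C_+\cap\{|z|>1\}$, where $\im\lambda>0$. We see that a breather gas with a smooth density, as in \cite{FGP}, can have $\limsup_{x\to+\infty}|q(x,0)|/x>0$.

\subsection{Schwartz perturbations of the background}

We prove Theorem \ref{T3}(ii). Let $K$ be a closed subarc of $\Gamma=\{e^{i\omega}:\pi/2<\omega<\pi\}$. On $\Gamma$,
\[
k=i\sin\omega,\qquad \theta=x\cos\omega-it\sin2\omega .
\]
Atoms on $\Gamma$ correspond to Akhmediev breathers. Throughout, $p=(0,1)$.

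\medskip
{\it Step 1. Smooth densities give Schwartz solutions.} Let $m=f\,d\omega$, where $f$ is smooth on the circle, $\supp f\subset K$ and $\|m\|\le1$. Since $\im\theta$ does not depend on $x$, Lemma \ref{bdd} bounds $q$ and $\sup_{K'}|\chi_2|$ uniformly for $x\in\R$, $|t|\le t_0$. Formula \eqref{diff} with $\tilde m=0$ gives
\begin{equation}\label{osc}
i(1-q)=\int\frac iz\chi_{12}\,e^{-2i\theta}f\,d\omega+\overline{\int\chi_{22}\,e^{-2i\theta}f\,d\omega}.
\end{equation}
Use \eqref{osc} and $\partial_x\chi_2=(U+i\lambda)\chi_2$ alternately. By induction, all $x$-derivatives of $q$, and of $\chi_2$ on $K'$, are bounded. By Cauchy's estimates, so are all $\omega$-derivatives of $\partial_x^j\chi_2$ on $K$. The phase $\cos\omega$ has no critical point on $K$. Differentiating \eqref{osc} and integrating by parts $n$ times, we obtain
\begin{equation}\label{sch}
(1+|x|)^n|\partial_x^j(q-1)|\le C_{n,j,t_0}\|f\|_{C^n},\qquad |t|\le t_0 .
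\end{equation}
With \eqref{nls}, this shows that $q-1\in C^\infty(\R;\mathcal S)$. It also shows that $q(\cdot,0)-1\in\mathcal U$ if $\|f\|_{C^{n_0}}\le\varepsilon$, for suitable $n_0$ and all small $\varepsilon$.

\medskip
{\it Step 2. Smoothing the atoms.} Let $\|m_0\|\le1/2$, and let $\kappa_s$ be given by Lemma \ref{peak}. Put
\[
\delta=e^{-s^{2/3}},\qquad L=\lceil s^{2/3}\rceil,\qquad N=\lceil s^2\rceil .
\]
For each atom $\zeta$, take a subarc of $K$ of length $N\delta$ with endpoint $\zeta$ and divide it into $N$ equal arcs. Since $\mu_p$ has no atoms, one of them, $A_\zeta=\{z_0e^{i\omega}:0\le\omega\le\delta\}$, has $\mu_p(A_\zeta)\le\|\mu_p\|/N$. For $0\le j<L$ define nodes and Lagrange weights
\[
z_j(u)=z_0e^{i(j+u)\delta/L},\qquad l_j(u)=\prod_{n\ne j}\frac{\zeta-z_n(u)}{z_j(u)-z_n(u)} .
\]
For complex $|u|\le2$ we have $|l_j(u)|\le(CNL)^L$. Fix $\eta\in C_c^\infty(0,1)$ with integral $1$, and define a measure $\varrho_\zeta$ on $A_\zeta$ by
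\[
\int F\,d\varrho_\zeta=\sum_{j=0}^{L-1}\int_0^1F(z_j(u))\,l_j(u)\,\eta(u)\,du .
\]
Its density at $z_j(u)$ is $(L/\delta)l_j(u)\eta(u)$. This density is smooth on the circle. By Cauchy's estimates in $u$, its $C^n$ norm is at most
\[
C_n(L/\delta)^{n+1}(CNL)^L=\exp\big(O_n(s^{2/3}\log s)\big).
\]
Also $\int F\,d\varrho_\zeta=F(\zeta)$ for polynomials of degree less than $L$. If $F$ is holomorphic on $K'$, its Taylor remainder of order $L$ at $\zeta$ is at most $(CN\delta)^L\sup_{K'}|F|$ on $A_\zeta$. Hence, for large $s$,
\begin{equation}\label{quad}
\Big|\int F\,d\varrho_\zeta-F(\zeta)\Big|\le(CN^2L\delta)^L\sup_{K'}|F|\le e^{-s^{4/3}/2}\sup_{K'}|F| .
\end{equation}

Replace each $\delta_\zeta$ in $\kappa_s$ by $\varrho_\zeta$, and call the result $f_s\,d\omega$. There are $O(s)$ atoms, each of size $O(e^{-s^{3/4}})$. Therefore
\begin{equation}\label{small}
\|f_s\|_{C^n}\to0\ \text{ for every }n,\qquad \mu_p(\supp f_s)=O(1/s).
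\end{equation}
Compare the potentials of $m_0+\kappa_s$ and $m_0+f_s\,d\omega$ at $(0,s)$ by \eqref{diff}. The integrands $\chi_{j2}\tilde\chi_{j2}e^{-2i\theta_s}$ are holomorphic on $K'$, and are bounded by $e^{Cs}$ in view of \eqref{exp}. By \eqref{quad}, the two values differ by $o(1)$.

\medskip
{\it Step 3. Iteration.} Start from $m_0=0$ and put $m_n=m_{n-1}+f^{(n)}d\omega$. Here $f^{(n)}$ is given by Lemma \ref{peak} and Step 2, applied to $m_{n-1}$ with $s=s_n\ge n$. By \eqref{small} and Lemma \ref{bdd}, we can take $s_n$ so large that
\[
\|f^{(n)}\|_{C^{n_0+n}}\le\varepsilon2^{-n},\qquad \mu_p(\supp f^{(n)})\le\varepsilon2^{-n},
\]
that the smoothing error at $(0,s_n)$ is at most $1$, and that each earlier value $q(0,s_j)$ changes by at most $2^{-n}$. Then $f=\sum f^{(n)}$ is smooth and $\|f\|_{C^{n_0}}\le\varepsilon$, so Step 1 applies. Since $\im k\le1$ on $K$ and $\mu_p(\supp m_{n-1})\le\varepsilon$, the potential of $f\,d\omega$ satisfies
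\begin{equation}\label{low}
|q(0,s_n)|\ge s_n\big(\Lambda_K(0,1)-5\varepsilon\big)-2\qquad\text{for all }n .
\end{equation}

\medskip
{\it Step 4. The constant.} On the upper semicircle, the Green function of $\C_+$ is
\[
G(e^{i\omega},e^{i\omega'})=2\sum_{n\ge1}\frac{\sin n\omega\,\sin n\omega'}n .
\]
So $\sigma^0=-\frac4\pi\sin2\omega\,d\omega$, $0<\omega<\pi$, has Green potential $-2\sin2\omega=2\im\theta(\cdot;p)$ there. This measure is positive on $\Gamma$ and odd under $\iota$. Let $\|\cdot\|_G$ be the Green energy norm. For $\mu\ge0$ on $K$ and $\sigma=\mu-\iota_*\mu$, formula \eqref{IG} gives
\[
\tfrac12\mathcal I(\mu)-2\int\im\theta\,d\mu=\tfrac14\|\sigma-\sigma^0\|_G^2-\tfrac14\|\sigma^0\|_G^2 .
\]
Let $K$ increase to $\Gamma$. For the competitor $\mu=\sigma^0|_K$, the first term tends to $0$ by dominated convergence. Hence $\mu_p-\iota_*\mu_p\to\sigma^0$ in energy, and so as distributions in $\C_+$. Test with smooth functions that have compact support in the second quadrant and lie between $0$ and $2\sin\omega$ on $\Gamma$. This yields
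\[
\liminf_{K\uparrow\Gamma}\Lambda_K(0,1)\ge\frac8\pi\int_{\pi/2}^{\pi}\sin\omega\,|\sin2\omega|\,d\omega=\frac{16}{3\pi}.
\]
Choose $K$ with $\Lambda_K(0,1)>c$, and then $\varepsilon$ small. Now \eqref{low} proves Theorem \ref{T3}(ii). \qed

\section{Solvability for defocusing NLS with NZBC}

Let $\nu=1$. We prove Theorem \ref{T4}. The implication (a)$\Rightarrow$(b) is trivial.

\subsection{General data}

{\it (b)$\Rightarrow$(c).} We use a Phragm\'en--Lindel\"of argument familiar from local Borg--Marchenko theorems; compare \cite{CG}. Take $t_0=0$ and define $\phi$ at $x=0$. Choose $R>1$ such that $|k|<R$ on $\supp r$, and such that $|\chi_{11}|\ge1/2$ and $|\phi|\le1$ at $x=0$ for $|k|\ge R$.

For $\xi>0$, let $f$ solve $f_x=Uf$ with $f(\xi)=(1,0)^T$. We have
\[
\partial_x(|f_1|^2-|f_2|^2)=-2\im k\,(|f_1|^2+|f_2|^2).
\]
So $|f_1(0)|^2-|f_2(0)|^2\ge e^{2\xi\im k}$ in $\C_+$. Thus $\phi_\xi=f_2(0)/f_1(0)$ is holomorphic in $\C_+$ and bounded by $1$. Since $\det(f,\psi_1)$ is independent of $x$,
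\[
\phi-\phi_\xi=\frac{\psi_{21}|_{x=\xi}}{f_1(0)\,\chi_{11}|_{x=0}}=O_\xi(e^{-2\xi\im k}),\qquad \im k\ge R .
\]
On $\im k=R$ the left side is bounded by $2$. The Phragm\'en--Lindel\"of principle gives $|\phi-\phi_\xi|\le2e^{-2\xi(\im k-R)}$. Let $\xi\to+\infty$. By Vitali's theorem, $\phi$ continues to $\C_+$ with $|\phi|\le1$. Letting $\xi\to-\infty$ gives the same in the lower half-plane. Finally, $\chi_{21}/\chi_{11}$ is meromorphic along $\R\setminus J$ and agrees with these bounded functions on both sides. So it is holomorphic there.

\medskip
{\it (c)$\Rightarrow$(a).} Move the given point to the origin and fix $p\ne0$. Let $[0,\tau^*)$ be the maximal interval on which P$(\tau p)$ is solvable. By Lemma \ref{dress}, $\psi(\tau p)=T(k;\tau)\psi(0)$, where $T$ is the transfer matrix of the Lax pair. It is entire, and $T^*\sigma_3T=\sigma_3$ for real $k$. Put
\[
f(k;\tau)=T(k;\tau)(1,\phi(k))^T,\qquad k\in\C\setminus J .
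\]
The following holds locally uniformly in $\tau$. As $k\to J$, the length $|f|$ stays bounded below and $\liminf(|f_1|^2-|f_2|^2)\ge0$. So $f_1\ne0$ near $J$, and $\limsup|f_2/f_1|\le1$. Near $\infty$ we have $f=\psi_1(\tau p)/\chi_{11}(0)$, so $f_1\ne0$ there too. By the argument principle, the number of zeros of $f_1$ in $\C\setminus J$ does not depend on $\tau$. It is zero at $\tau=0$. By the maximum principle, $\phi(k;\tau p)=f_2/f_1$ is bounded by $1$. Thus (c) holds at $\tau p$ for all $\tau<\tau^*$.

The Riccati equation $\phi_x=\bar q-2ik\phi-q\phi^2$ gives
\begin{equation}\label{ric}
\phi=-\frac{i\bar q}{2k}+\frac{\bar q_x}{4k^2}+O(k^{-3}).
\end{equation}
By Cauchy's estimates, $q$ and $q_x$ are bounded along the segment. Suppose $\tau^*<\infty$. Then $T$ converges locally uniformly in $k$ as $\tau\to\tau^*$. So $\chi$ converges uniformly on a large circle and, by the maximum principle, on its exterior. The limit solves P$(\tau^*p)$. This contradicts the openness in Lemma \ref{dress}, and (a) follows.

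To bound $q$, write $k=k_0+\frac{|J|}4(w+w^{-1})$, where $k_0$ is the midpoint of $J$ and $|w|<1$. By \eqref{ric}, $\phi=-2i\bar qw/|J|+O(w^2)$. The Schwarz lemma gives $|q|\le|J|/2$.

\subsection{Data in the upper half-plane}

Now $J=[-1,1]$. Let $\Delta\subset\C_+$ be a closed hyperbolic disc centred at $i$ that contains $\supp\alpha$.

\medskip
{\it (d)$\Rightarrow$(a).} First let $\alpha=\pi z\mu$. The measure $\hat\mu=e^{-2i\theta}\mu$ is positive. We seek a row $y$ of $\chi$ in the $S$-invariant form
\[
y_1(z)=n(z)+i\int\frac{f(\zeta)\,d\hat\mu(\zeta)}{z-\zeta},\qquad y_2(z)=\frac iz\,y_1(1/z),
\]
with $n=1$ for the first row and $n=-i/z$ for the second. The normalization holds. The Dbar equation reduces to $f(\eta)=y_1(\bar\eta)$, that is,
\[
f(\eta)+\int\frac{i\,f(\zeta)}{\zeta-\bar\eta}\,d\hat\mu(\zeta)=n(\bar\eta).
\]
Since $i/(\zeta-\bar\eta)=\int_0^\infty e^{i\zeta u}\,\overline{e^{i\eta u}}\,du$, the integral operator is bounded and nonnegative on $L^2(\hat\mu)$. So the equation is solvable for all $(x,t)$.

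For general $\alpha$ satisfying (d), enlarge $\Delta$ to contain $\supp\mu$. Then $\mathcal C(\alpha-\pi z\mu)$ vanishes outside $\Delta$. Add $\mathcal C(\alpha-\pi z\mu)\psi_2$ to $\psi_1$ in $\C_+$, and extend to the lower half-plane by $S$. This solves P for $\alpha$, with the same potential.

\medskip
{\it (a)$\Rightarrow$(d).} Work at the origin, where (c) holds. In $\C_+$ the column $\psi_2$ is holomorphic, and $\psi_1=(\mathcal C\alpha)\psi_2+e$ with $e$ holomorphic. Since $\det(e,\psi_2)=\gamma$, the column $\psi_2$ has no zeros in $\C_+$. By \eqref{conj}, $\psi_{12}=\phi^\#\psi_{22}$ in $\Omega_1=\C_+\cap\{|z|>1\}$. So $\psi_{22}\ne0$ in $\Omega_1$, and
\[
\psi_1=\frac{\gamma}{\psi_{22}(1-\phi\phi^\#)}\begin{pmatrix}1\\ \phi\end{pmatrix}\qquad\text{in }\Omega_1\setminus\Delta .
\]
The right side is holomorphic in $\Omega_1$, because $|\phi|<1$. The symmetry $\psi_1(z)=-\frac iz\sigma_1\overline{\psi_1(1/\bar z)}$ gives a similar continuation inside the unit circle. The continued $\psi_1-e$ remains proportional to $\psi_2$. Hence $\mathcal C\alpha$ continues from $\C\setminus\Delta$ to a function $\hat c$ that is holomorphic off the arc $\Delta\cap\{|z|=1\}$.

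With the continued $\psi_1$, put
\[
F=\frac{\psi_{11}\psi_{22}+\psi_{12}\psi_{21}}\gamma=P\hat c+F_0,\qquad P=\frac{2\psi_{12}\psi_{22}}\gamma .
\]
Here $P$ and $F_0$ are holomorphic in $\C_+$. The function $F$ equals $(1+\phi\phi^\#)/(1-\phi\phi^\#)$ for $|z|>1$, and the negative of this for $|z|<1$. These formulas define $F$ everywhere off the circle. They give ${\rm Re}\,F>0$ outside, $F(\infty)=1$, and $F(1/\bar z)=-\overline{F(z)}$. By Herglotz's theorem,
\[
F(z)=\int_{|\zeta|=1}\frac{z+\zeta}{z-\zeta}\,d\sigma(\zeta),\qquad \sigma\ge0 .
\]
On the open upper semicircle the symmetries give $\psi_{12}=\frac iz\overline{\psi_{22}}$, so $P=|\psi_{22}|^2/\im z>0$. Therefore $\hat c$ is locally integrable and $\db\hat c=\pi z\mu$, where $\mu=2\sigma/P$ on that semicircle. This measure is nonnegative and supported in $\Delta$. Thus $\mathcal C\alpha=\mathcal C(\pi z\mu)$ near $\infty$, which is (d). \qed

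\section{Conclusions}

The solvability hypothesis of \cite{ZJW} holds for all admissible focusing data. In the defocusing case it must be restricted to symmetric solutions, and global solvability is decided at a single point by condition (c). For data in the upper half-plane, only dark soliton gases are globally solvable.

The focusing solutions need not be bounded. Their amplitude grows at most linearly, and the largest rate for a breather gas with spectrum in $K$ is $\Lambda_K$. Linear growth in time is also the optimal order for Schwartz perturbations of the background. For a background of modulus $q_0$, the constant in Theorem \ref{T3}(ii) becomes $16q_0^3/(3\pi)$.

The lower bounds hold along sequences of points and for specially constructed data, so they are consistent with the generic asymptotics of \cite{BM}. We have not shown that $16/(3\pi)$ is the best constant for small Schwartz perturbations. Dbar data whose support reaches $0$ or $\infty$ are not treated here.

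\appendix
\setcounter{section}{1}
\setcounter{equation}{0}
\section*{Appendix}

\begin{lemma}\label{alt}
Let $\Omega=\{\im k\ge0,\ |k|\ge R\}$. Let $T(k)$ be an entire $2\times2$ matrix that is unitary on $\R$. Let $M(k)$ be bounded and continuous on $\Omega$ and holomorphic inside, with
\[
M=I+\frac a{2k}+O(k^{-2}),\qquad a_{12}=iq,\quad a_{21}=i\bar q .
\]
Suppose that, in the operator norm, $\big|\log\|M\|-\log\|T\|\big|\le D$ on $\Omega\cap\{|k|\le2R\}$, and $\log\|M\|\le DR^2/k^2$ on $\Omega\cap\R$. Then $|q|\le36RD+\frac12|\tr a|$.
\end{lemma}

\begin{proof}
Let $A$ be the maximum of $\log^+\|M\|$ on the semicircle $|k|=R$. The function $\log\|M\|$ is subharmonic and bounded above. Comparing boundary values gives
\begin{equation}\label{maj}
\log\|M(k)\|\le\frac{2A}\pi\arg\frac{k-R}{k+R}+2DR\,\frac{\im k+R}{|k+iR|^2},\qquad k\in\Omega .
\end{equation}
On $|k|=2R$ the argument is at most $\arctan\frac43<\frac\pi3$, and the last term is at most $2D$. So $\log\|T\|\le\frac23A+3D$ there. Since $\log\|T\|=0$ on $\R$, the same bound holds in the half-disc $|k|\le2R$. Hence $A\le\frac23A+4D$, that is, $A\le12D$.

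Now \eqref{maj} gives $\log\|M(iy)\|\le18RD/y$. As $y\to\infty$, the quantity $2y\log\|M(iy)\|$ tends to the largest eigenvalue of the Hermitian part of $-ia$. That eigenvalue is at least $|q|-\frac12|\tr a|$.
\end{proof}

The second lemma is a version, with a free number of points, of the convergence theorem for weighted Fekete points \cite{ST}.

\begin{lemma}\label{fek}
Let $K$ be as in Theorem \ref{T2}, and let $\varphi$ be real and continuous on $K$. Then $E(\mu)=\frac12\mathcal I(\mu)-\int\varphi\,d\mu$ has a unique minimizer $\mu^\varphi$ among finite positive measures on $K$. Let $\varphi_s$ be real and continuous, with $\varphi_s/s\to\varphi$ uniformly as $s\to\infty$. Then there are finite sets $X_s\subset K$, with functions $B_s$ as in \eqref{B}, such that
\begin{equation}\label{opt}
|B_s|e^{\varphi_s}\le1\ \text{ on }K,\qquad |B_s'|e^{\varphi_s}\ge c_K>0\ \text{ on }X_s,
\end{equation}
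and $s^{-1}\sum_{\zeta\in X_s}\delta_\zeta\to\mu^\varphi$ weak$^*$.
\end{lemma}

\begin{proof}
Let $G(z,\zeta)=\log|(z-\bar\zeta)/(z-\zeta)|$. Then $g(z,\zeta)=G(z,\zeta)-G(z,\iota\zeta)$, and $G(\iota z,\iota\zeta)=G(z,\zeta)$. Hence
\begin{equation}\label{IG}
\mathcal I(\mu)=\tfrac12\|\mu-\iota_*\mu\|_G^2 .
\end{equation}
The Green energy of a nonzero signed measure of finite energy is positive \cite{ST}. So $E$ is strictly convex where it is finite.

The kernel $g$ is symmetric, and $g+\log|z-\zeta|$ is continuous on $K\times K$. Let $\mathcal I_M$ be the energy with the continuous kernel $\min(g,M)$. By compactness, the minimum of $\mathcal I_M$ over probability measures increases to that of $\mathcal I$, which lies in $(0,\infty]$. So $\mathcal I_M(\mu)\ge c\|\mu\|^2$ for all $\mu\ge0$, with some $c>0$, when $M$ is large. Thus $E$ is coercive and lower semicontinuous, and $\mu^\varphi$ exists and is unique.

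For a finite set $X\subset K$ put $\mu_X=s^{-1}\sum_{\zeta\in X}\delta_\zeta$ and
\[
H_s(X)=\frac12\sum_{\substack{z,\zeta\in X\\ z\ne\zeta}}g(z,\zeta)-\sum_{\zeta\in X}\varphi_s(\zeta).
\]
Then
\begin{equation}\label{coe}
s^{-2}H_s(X)\ge\tfrac12\mathcal I_M(\mu_X)-\frac{M\|\mu_X\|}{2s}-\int\frac{\varphi_s}s\,d\mu_X .
\end{equation}
So every set with $H_s(X)\le H_s(\emptyset)=0$ has $O(s)$ points. By lower semicontinuity, $H_s$ has a minimizer $X_s$ among all finite sets.

Adding a point $z\notin X_s$ cannot decrease $H_s$. This is the first inequality in \eqref{opt}. Removing a point $\zeta\in X_s$ cannot decrease $H_s$ either, so $\sum_{z\in X_s\setminus\{\zeta\}}g(z,\zeta)\le\varphi_s(\zeta)$. This is the second inequality, because
\[
|B_s'(\zeta)|=\frac{1+|\zeta|^2}{2\im\zeta\,|1+\zeta^2|}\exp\Big(-\sum_{z\in X_s\setminus\{\zeta\}}g(z,\zeta)\Big).
\]

Take $\lfloor s\|\mu^\varphi\|\rfloor$ independent points with law $\mu^\varphi/\|\mu^\varphi\|$, or no points if $\mu^\varphi=0$. They are almost surely distinct, and the mean of $H_s$ is $s^2E(\mu^\varphi)+o(s^2)$. Hence $\limsup s^{-2}H_s(X_s)\le E(\mu^\varphi)$. Let $\mu$ be any weak$^*$ limit point of $\mu_{X_s}$. Letting $s\to\infty$ and then $M\to\infty$ in \eqref{coe} gives $E(\mu)\le E(\mu^\varphi)$. Therefore $\mu=\mu^\varphi$.
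\end{proof}

\end{document}
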